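\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\def\G{\Gamma}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\calf{\mathcal F}
\def\calp{\mathcal P}
\def\calt{\mathcal T}
\def\calv{\mathcal V}
\def\aut{\mathrm{Aut}}
\def\out{\mathrm{Out}}
\def\gl{\mathrm{GL}}
\def\FS{\mathrm{FS}}
\def\st{\mathrm{st}}
\def\lk{\mathrm{lk}}

\title[Acylindrical hyperbolicity of $\out(A_\G)$]{Which outer automorphism groups of right-angled Artin groups are acylindrically hyperbolic?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all finite graphs $\G$ for which $\out(A_\G)$ is acylindrically hyperbolic. The criterion is read from the vertices that take part in a transvection or a non-inner partial conjugation. The obstructions come from kernels of restriction homomorphisms, viewed as relative automorphism groups in the manner of Day and Wade.

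The main technical work concerns free products. We construct an explicit element of a Fouxe-Rabinovitch group that is loxodromic and WPD on the free splitting graph. It follows that $\out(G)$ is acylindrically hyperbolic whenever $G$ is finitely generated and has at least three factors in its Grushko decomposition.
\end{abstract}

\maketitle

\section{Introduction}

The right-angled Artin group (RAAG) $A_\G$ of a finite graph $\G$ is generated by the vertices of $\G$, subject to the relations that adjacent vertices commute. The groups $\out(A_\G)$ include $\out(\F_n)$ and $\gl(n,\Z)$, and these two families lie on opposite sides of a basic divide. A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a Gromov hyperbolic space \cite{Osin}. The group $\out(\F_n)$ has this property for $n\geq2$ \cite{BF}, whereas $\gl(n,\Z)$ does not for $n\geq 3$. It is natural to ask where the line falls for a general graph.

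For $\aut(A_\G)$ the answer is known. Genevois proved that this group is acylindrically hyperbolic exactly when $\G$ has at least two vertices and is not a join \cite{Gen}; see also \cite{GenH}. The question for $\out(A_\G)$ was taken up by Baik and Kim \cite{BK}. They answered it for graphs with no separating intersection of links (SIL), and obtained partial results when a SIL is present. The remaining class is large: it accounts, up to finite index, for every non-abelian RAAG \cite{Wiedmer}. In this article we answer the question for every graph.

A vertex $v$ \emph{dominates} $u$, written $u\leq v$, if $\lk(u)\subset\st(v)$. We call $v$ \emph{active} if $\G-\st(v)$ has at least two components, or if $v$ dominates or is dominated by another vertex. The \emph{active subgraph} $Y$ is the full subgraph spanned by the active vertices. For $y\in Y$, a component of $\G-\st(y)$ is \emph{passive} if it is disjoint from $Y$. We write $\lk(Y)$ for the set of vertices adjacent to every vertex of $Y$.

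\begin{thmA}\label{th:main}
Let $\G$ be a finite graph with active subgraph $Y$. Then $\out(A_\G)$ is acylindrically hyperbolic if and only if one of the following holds.
\begin{enumerate}
\item $Y$ consists of two vertices that dominate each other, and for each $y\in Y$ the graph $\G-\st(y)$ has at most one component.
\item $Y$ has at least two vertices and is not a join, and there is a subgraph $C$ which, for every $y\in Y$, is the unique passive component of $\G-\st(y)$.
\item $Y$ meets at least three components of $\G-\lk(Y)$, and no $\G-\st(y)$ with $y\in Y$ has a passive component.
\end{enumerate}
\end{thmA}

In the three cases, $\out(A_\G)$ maps with finite kernel to $\gl(2,\Z)$, to $\aut(A_Y)$, and to $\out(A_Y)$, respectively. In the last case $A_Y$ is a free product, and we need a theorem about free products that holds well beyond RAAGs.

Let $G=A_1\ast\dots\ast A_k\ast\F_m$ and $\calf=\{A_1,\dots,A_k\}$. We write $\out(G;\calf)$ for the group of outer automorphisms that permute the conjugacy classes of the $A_i$. The \emph{Fouxe-Rabinovitch group} $\out(G;\calf^t)$ is the subgroup acting by a conjugation on each $A_i$.

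\begin{thmA}\label{th:free}
Suppose that the groups $A_i$ are nontrivial and finitely generated, and that $k+m\geq3$. Then every group $H$ with $\out(G;\calf^t)\leq H\leq\out(G;\calf)$ is acylindrically hyperbolic.
\end{thmA}

The case $k=0$ is due to Bestvina and Feighn \cite{BF}. For $k\geq1$, actions on hyperbolic graphs and loxodromic elements are available from \cite{HM,Horbez,Gupta,GuH}. The difficulty is properness: the relative outer space need not be locally finite, and its point stabilizers involve the groups $\aut(A_i)$. We know of no earlier proof of Theorem~\ref{th:free} in this generality. Automorphisms preserve the Grushko factors up to conjugacy and permutation, so we obtain:

\begin{corA}
If $G$ is finitely generated and its Grushko decomposition has at least three factors, counting infinite cyclic ones, then $\out(G)$ is acylindrically hyperbolic.
\end{corA}

\subsection{Restriction maps and forced turns}

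Our starting point is the work of Day and Wade \cite{DW}, which refines the restriction maps of Charney, Crisp and Vogtmann \cite{CCV}. Day and Wade showed that the kernel of a restriction map is a relative automorphism group, generated by the standard generators that it contains. Repeated restriction then breaks $\out(A_\G)$ into abelian groups, general linear groups and Fouxe-Rabinovitch groups. They used this to build classifying spaces.

We use the same kernels as a supply of normal subgroups. In an acylindrically hyperbolic group, any two infinite normal subgroups have infinite intersection. The whole group must therefore be visible, up to finite kernel, from the bottom piece of the decomposition. In Section~\ref{s:necessary} we locate this piece using a smallest SIL, and translate the finiteness of the kernel into conditions (1)--(3).

Theorem~\ref{th:free} is proved in Section~\ref{s:free}. We build an automorphism whose iterated edge images turn back at every direction of a Bass--Serre tree except one. A version of Whitehead's cut vertex lemma then forces the turn at this last direction, simultaneously for all elements of a free factor. The resulting control is independent of the vertex groups. Detecting position along an axis with Whitehead's lemma is an idea of Algom-Kfir \cite{AK}, and train tracks with one exceptional direction are modelled on the lone axes of Mosher and Pfaff \cite{MP}.

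Section~\ref{s:sufficient} completes the proof of Theorem~\ref{th:main}, and Section~\ref{s:examples} gives examples.

\section{Background}

\subsection{Special subgroups and generators}

Subgraphs are full, and we identify them with their vertex sets. For a subgraph $\Delta$, let $\lk(\Delta)$ be the set of vertices adjacent to all of $\Delta$, with $\lk(\varnothing)=\G$. Put $\st(\Delta)=\Delta\cup\lk(\Delta)$, and let $Z(\Delta)$ consist of the vertices of $\Delta$ adjacent to all its other vertices. The subgroup $A_\Delta$ has centralizer $A_{\lk(\Delta)\cup Z(\Delta)}$ and normalizer $A_{\st(\Delta)}$ \cite[Proposition~2.1]{DW}. We write $\partial\Delta$ for the set of vertices outside $\Delta$ with a neighbor in $\Delta$.

By Laurence's theorem \cite{Laurence}, $\aut(A_\G)$ is generated by graph symmetries together with:
\begin{itemize}
\item \emph{inversions} $\iota_u\colon u\mapsto u^{-1}$;
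\item \emph{transvections} $\rho_u^v\colon u\mapsto uv$, for distinct vertices $u\leq v$;
\item \emph{extended partial conjugations} $\pi^v_J$, which conjugate a union $J$ of components of $\G-\st(v)$ by $v$.
\end{itemize}
Vertices that are not mentioned are fixed. These three types generate a normal subgroup of finite index in $\out(A_\G)$ \cite[Section~3.1]{DW}, which we denote by $O$.

Transvections have infinite order in $O$. So does $\pi_J^v$, unless $J$ is empty or is all of $\G-\st(v)$, in which case it is inner. Replacing $J$ by its complement in $\G-\st(v)$ inverts the outer class of $\pi^v_J$.

\subsection{Invariant subgraphs and restriction maps}

A subgraph $\Delta$ is \emph{invariant} if it is upwards closed under $\leq$ and, for each $v\notin\Delta$, it meets at most one component of $\G-\st(v)$. These are exactly the subgraphs for which $O$ preserves the conjugacy class of $A_\Delta$ (\cite{GS}; see \cite[Proposition~2.3]{DW}). In this case there is a restriction map $R_\Delta\colon O\to\out(A_\Delta)$.

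An outer automorphism \emph{acts trivially} on $\Delta$ if it has a representative fixing $A_\Delta$ pointwise. Let $O_\Delta\leq O$ be the subgroup of such elements. If $\Delta$ is invariant then $O_\Delta=\ker R_\Delta$, so $O_\Delta$ is normal in $O$.

\begin{theorem}[Day--Wade {\cite[Theorem~D and Lemma~2.2]{DW}}]\label{th:DW}
The group $O_\Delta$ is generated by the elements $\iota_u$ and $\rho_u^v$ with $u\notin\Delta$, together with the elements $\pi_J^v$ for which $J$ contains all or none of $\Delta-\st(v)$.
\end{theorem}

A \emph{SIL} is a triple $(y,z,C)$ in which $y,z$ are distinct non-adjacent vertices and $C$ is a component of both $\G-\st(y)$ and $\G-\st(z)$. Equivalently, $C$ is a component of $\G-(\lk(y)\cap\lk(z))$ containing neither $y$ nor $z$.

\subsection{Acylindrical hyperbolicity}

Suppose that $H$ acts on a hyperbolic graph with a base vertex $\xi$. A loxodromic element $\phi$ is \emph{WPD} if for every $D$ there is an $N$ such that only finitely many elements of $H$ move both $\phi^{-N}\xi$ and $\phi^N\xi$ by at most $D$. A group that is not virtually cyclic and has such an element is acylindrically hyperbolic \cite[Theorem~1.2]{Osin}.

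\begin{lemma}\label{le:ah}
Let $H$ be acylindrically hyperbolic.
\begin{enumerate}[(a)]
\item Every subgroup containing an infinite normal subgroup of $H$ is acylindrically hyperbolic. In particular, nilpotent normal subgroups are finite.
\item Any two infinite normal subgroups of $H$ have infinite intersection. In particular, $H$ is not a product of two commuting infinite subgroups.
\item A group that maps onto $H$ with finite kernel is acylindrically hyperbolic.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a non-elementary acylindrical action of $H$. Every infinite normal subgroup acts non-elementarily \cite[Section~7]{Osin}, which gives (a).

For (b), choose independent loxodromic elements, one in each normal subgroup. Large powers of them generate a free group of rank two, and the commutator of these powers lies in both subgroups. If $H$ were a product of two commuting infinite subgroups, their intersection would be infinite and central, contrary to (a).

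For (c), pull back the action.
\end{proof}

\section{Normal subgroups from separators}\label{s:necessary}

In this section we assume that $\out(A_\G)$ is acylindrically hyperbolic, and show that one of the conditions in Theorem~\ref{th:main} holds. By Lemma~\ref{le:ah}, the group $O$ is acylindrically hyperbolic too.

\subsection{Graphs without a SIL}

This case is covered by \cite{BK}. We include the short argument.

\begin{proposition}\label{pr:nosil}
If $\G$ has no SIL, then condition (1) holds.
\end{proposition}

\begin{proof}
In the absence of a SIL, the kernel of the action of $O$ on $H_1(A_\G)$ is free abelian and is generated by the partial conjugations (see \cite[Section~2.4]{Sale}). This kernel is trivial by Lemma~\ref{le:ah}. Hence each $\G-\st(v)$ has at most one component, and $O$ is a group of block triangular integer matrices. The blocks are the equivalence classes $X$ of the preorder $\leq$.

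The block unipotent matrices in $O$ form a torsion-free nilpotent normal subgroup, which must be trivial. Thus $u\leq v$ implies $v\leq u$, and $O\cong\prod_X\gl(|X|,\Z)$. By Lemma~\ref{le:ah}, exactly one factor is infinite, and this factor is acylindrically hyperbolic. Acylindrically hyperbolic groups are SQ-universal \cite{DGO}, and by Margulis' normal subgroup theorem $\gl(n,\Z)$ is not SQ-universal for $n\geq3$. So the infinite factor is $\gl(2,\Z)$.
\end{proof}

\subsection{A smallest SIL}

Now suppose that $\G$ has a SIL. Choose one, $(y,z,C)$, with $|\partial C|$ as small as possible, and set
\[L=\partial C,\qquad \Lambda=\lk(L).\]
Then $y,z\in\Lambda$, and $\G-L$ has at least two components.

Every component $D$ of $\G-L$ satisfies $\partial D=L$. Indeed, otherwise $D$ would contain neither $y$ nor $z$, and $(y,z,D)$ would be a SIL with smaller boundary. In particular, a component consisting of a single vertex lies in $\Lambda$.

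\begin{lemma}\label{le:invariant}
The subgraph $L$ is invariant. If $D$ is a component of $\G-L$, then $D\cup L$ is invariant when $|D|\geq2$, and $\G-D$ is invariant when $D\cap\Lambda=\varnothing$.
\end{lemma}

\begin{proof}
A vertex of $L$ has neighbors in two components of $\G-L$, so any vertex dominating it lies in $L$. If $v\notin L$, then a component not containing $v$ misses $\st(v)$ and has a neighbor of every vertex of $L$. So $L$ meets at most one component of $\G-\st(v)$.

Suppose that $|D|\geq2$. Each vertex of $D\cup L$ has a neighbor in $D$, so $D\cup L$ is upwards closed. If $v\notin D\cup L$, then $\st(v)$ misses $D$, and $(D\cup L)-\st(v)$ is connected.

Suppose that $D\cap\Lambda=\varnothing$, and let $v\in D$. By the previous two paragraphs, a vertex $u\notin D$ with $u\leq v$ would have to form a component of $\G-L$ on its own. Then $L=\lk(u)\subset\lk(v)$, contradicting $v\notin\Lambda$. Finally, some vertex of $L$ is not adjacent to $v$, and it has a neighbor in every component other than $D$. Hence $(\G-D)-\st(v)$ is connected.
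\end{proof}

There are two cases, according to whether some component can serve as a basepoint.

\begin{proposition}\label{pr:based}
Suppose that some component of $\G-L$ misses $\Lambda$, or that $\G-L$ has exactly two components. Then condition (2) holds.
\end{proposition}

\begin{proof}
If a component misses $\Lambda$, we may take it to be $C$. If there are two components, the one other than $C$ contains both $y$ and $z$. Either way, $\G-C$ is invariant by Lemma~\ref{le:invariant}.

\textbf{Step 1. $|C|\geq2$.}

Suppose that $C=\{c\}$. By Theorem~\ref{th:DW}, the normal subgroup $O_{\G-C}$ is generated by $\iota_c$ and the automorphisms $c\mapsto cv$ and $c\mapsto vc$, where $v\neq c$ dominates $c$. The right multiplications and the left multiplications generate two commuting infinite subgroups. Their product has index at most two in $O_{\G-C}$, which contradicts Lemma~\ref{le:ah}.

It follows that $C\cup L$ is invariant as well.

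\textbf{Step 2. A normal subgroup.}

Let $\Theta=(\Lambda-C)\cup Z(L)$, so that $A_\Theta$ is the centralizer of $A_L$ in $A_{\G-C}$. For $w\in A_\Theta$, let $\pi_C^w$ act as conjugation by $w$ on $A_{C\cup L}$ and as the identity on $A_{\G-C}$. The classes of these automorphisms form a subgroup $K\leq O$.

Each generator of $O$ has a representative preserving both $A_{C\cup L}$ and $A_{\G-C}$. For inversions and transvections this follows from upwards closure. For $\pi^v_J$ it is automatic if $v\in L$. Otherwise, invariance lets us replace $J$ by its complement if necessary, so that $J$ misses whichever of $C\cup L$ and $\G-C$ does not contain $v$. Such a representative $\alpha$ preserves $A_L$ and $A_\Theta$, and
\begin{equation}\label{eq:conj}
\alpha\,\pi_C^w\,\alpha^{-1}=\pi_C^{\alpha(w)}.
\end{equation}
Hence $K$ is normal in $O$.

Suppose that $\pi_C^w$ is conjugation by $g$. No vertex of $C$ is adjacent to $y$, so $g$ lies in the center of $A_{\G-C}$. The element $g^{-1}w\in A_{\G-C}$ centralizes $A_{C\cup L}$, so it lies in $A_{Z(L)}$. Thus $w$ is central in $A_\Theta$. Setting $Y_0=\Theta-Z(\Theta)$, we conclude that $K$ is the direct product of an abelian group and a copy of the centerless group $A_{Y_0}$.

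Since $y,z\in Y_0$, the group $K$ is infinite. By Lemma~\ref{le:ah}, its center is finite and $Y_0$ is not a join. The action of $O$ on $K/Z(K)$ gives a homomorphism
\[\theta\colon O\to\aut(A_{Y_0}),\]
whose kernel meets $K$ in the finite group $Z(K)$. So $\ker\theta$ is finite, again by Lemma~\ref{le:ah}.

\textbf{Step 3. Reading off the graph.}

By \eqref{eq:conj}, the image of a generator under $\theta$ is found by applying the representative above and then deleting all letters outside $Y_0$. Therefore $\theta$ kills $\rho_u^v$ unless $u,v\in Y_0$, and it kills $\pi_J^v$ unless $v\in Y_0$. As $\theta$ kills no element of infinite order, every active vertex lies in $Y_0$.

Conversely, let $v\in Y_0$. Then $C$ is a component of $\G-\st(v)$, and another component contains a vertex of $Y_0$. So $v$ is active. Thus $Y=Y_0$ and $C$ is passive. A second passive component $J$ of $\G-\st(v)$ would give an element $\pi_J^v$ of infinite order in $\ker\theta$.
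\end{proof}

\begin{proposition}\label{pr:unbased}
Suppose that $\G-L$ has at least three components and that all of them meet $\Lambda$. Then condition (3) holds.
\end{proposition}

\begin{proof}
Each element of $O$ has a representative preserving $A_L$, and this acts on $A_{\st(L)}/A_L\cong A_\Lambda$. We obtain a homomorphism $\theta\colon O\to\out(A_\Lambda)$.

Let $K$ be the intersection of $O_L$ with the groups $O_{D\cup L}$, where $D$ runs over the components of $\G-L$ with at least two vertices. This is normal by Lemma~\ref{le:invariant}. It is infinite because it contains $\pi_C^y$.

We claim that $K\cap\ker\theta$ is abelian. An element of this group has a representative $\alpha$ that fixes $A_L$ pointwise and induces the identity on $A_\Lambda$. If $|D|\geq2$, then $\alpha$ acts on $A_{D\cup L}$ as conjugation by an element $g_D$ centralizing $A_L$, so $g_D\in A_\Lambda\times A_{Z(L)}$. The first coordinate of $g_D$ centralizes the nontrivial free factor $A_{\Lambda\cap D}$ of $A_\Lambda$. Hence
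\[g_D\in A_{Z(\Lambda\cap D)}\times A_{Z(L)}.\]
If $D=\{x\}$, then $\alpha(x)$ centralizes $A_L$, so $\alpha(x)\in xA_{Z(L)}$. Automorphisms of this form fix all the abelian groups just mentioned pointwise, so any two of them commute. This proves the claim.

By Lemma~\ref{le:ah}, first $K\cap\ker\theta$ and then $\ker\theta$ are finite. Transvections preserve $A_L$, and so does $\pi_J^v$ after possibly replacing $J$ by its complement. Their images under $\theta$ are computed by deleting the letters outside $\Lambda$. As in Step~3 above, it follows that $Y\subset\Lambda$.

For $v\in\Lambda$, at least two components of $\G-L$ are components of $\G-\st(v)$. So $Y=\Lambda$. Since $Y$ meets more than one component of $\G-L$, we have $\lk(Y)=L$. Finally, a passive component $J$ of $\G-\st(v)$ would give an element $\pi_J^v$ of infinite order in $\ker\theta$.
\end{proof}

Propositions~\ref{pr:nosil}, \ref{pr:based} and \ref{pr:unbased} prove the forward implication of Theorem~\ref{th:main}.

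\section{Fouxe-Rabinovitch groups}\label{s:free}

We now prove Theorem~\ref{th:free}. In view of \cite{BF} we may assume that $k\geq1$. Set $n=k+m-1\geq2$. An element of $G$ is \emph{peripheral} if it is conjugate into some $A_i$.

The \emph{free splitting graph} $\FS$ has a vertex for each one-edge splitting of $G$ over the trivial group in which every $A_i$ is elliptic. Two splittings are adjacent if they have a common refinement. The group $\out(G;\calf)$ acts on $\FS$.

\begin{theorem}[Handel--Mosher \cite{HM}, Horbez \cite{Horbez}]\label{th:FS}
The graph $\FS$ is connected and Gromov hyperbolic.
\end{theorem}

\subsection{Peripheral trees and turns}

Let $\calv$ be the set of all conjugates of the groups $A_i$, with $G$ acting by conjugation. A \emph{peripheral tree} is a $G$-invariant simplicial tree with vertex set $\calv$ in which no nontrivial element fixes or inverts an edge. Such a tree has $n$ orbits of edges. The group $\out(G;\calf)$ permutes the peripheral trees.

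If $S$ and $T$ are peripheral trees, then the endpoints of each edge of $S$ span a \emph{$T$-geodesic}. In particular, the metrics $d_S$ and $d_T$ on $\calv$ are bi-Lipschitz equivalent. Every non-peripheral element has an axis in each peripheral tree.

A \emph{direction} is an oriented edge, based at its initial vertex. A \emph{turn} is a pair of distinct directions at one vertex. A \emph{U-turn at $e$} is a turn $\{e,ae\}$, where $a\neq1$ fixes the initial vertex of $e$. Since $G$ acts freely on directions, replacing edges of $S$ by their $T$-geodesics takes U-turns to U-turns.

An \emph{edge loop} of $S$ is a product $aa'$, where $a$ and $a'$ are nontrivial and fix the two endpoints of an edge $e$ of $S$. Its axis in $S$ consists of translates of $e$, joined by U-turns. So its axis in $T$ is a concatenation of translates of the $T$-geodesic of $e$.

A \emph{sparse family} is a set of elements of one of the following two kinds:
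\begin{enumerate}[(a)]
\item all non-peripheral elements conjugate into $B$ or $B'$, where $G=B\ast B'$ is a nontrivial free product and each $A_i$ is conjugate into a factor;
\item all edge loops of a peripheral tree.
\end{enumerate}

The next lemma is the form of Whitehead's cut vertex lemma that we need. Looking at the last fold of a Stallings sequence is the method of Heusener and Weidmann \cite{HW}.

\begin{lemma}\label{le:whitehead}
Let $T$ be a peripheral tree, and let $\calp$ be the set of axes in $T$ of a sparse family. Then one of the following holds.
\begin{enumerate}[(i)]
\item There are two orbits of directions at which $\calp$ takes no U-turn.
\item There are directions $e,e'$ such that $\calp$ takes no U-turn at $e$, and takes no turn containing $e$ other than $\{e,e'\}$.
\item Every turn taken by $\calp$ is a U-turn.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that either (i) or (iii) holds, or there is a cocompact $G$-tree $S$ with an equivariant map $f\colon S\to T$ such that:
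\begin{itemize}
\item each $A_i$ is elliptic in $S$;
\item $f$ takes edges to edges and is not injective;
\item the lines of $\calp$ lift to $S$, and their lifts cover $S$.
\end{itemize}

For a family of kind (b), subdivide the given peripheral tree and map its edges to their $T$-geodesics. If this map is injective, the given tree is $T$ and (iii) holds.

For a family of kind (a), let $T_B$ and $T_{B'}$ be the minimal subtrees of $B$ and $B'$ in $T$. Each is a vertex or a union of axes. Form $S$ by replacing the vertices of the Bass--Serre tree of $B\ast B'$ with copies of $T_B$ and $T_{B'}$, as follows.

If $T_B$ and $T_{B'}$ are disjoint, join them by a copy of the shortest path between them, and extend equivariantly. The natural map to $T$ is then locally injective, hence an isomorphism. So $\calp$ misses an orbit of edges, and (i) holds.

Otherwise glue $T_B$ to $T_{B'}$ at a common vertex $v$, and extend equivariantly. The natural map $f$ is as required unless it is an isomorphism. Suppose that it is one. At least one of $B$ and $B'$, say $B'$, meets the stabilizer of $v$ trivially. Then $T_{B'}$ has at least two directions at $v$. Each edge of $T$ lies in a unique copy of $T_B$ or $T_{B'}$, and each line of $\calp$ stays in one copy. So these directions lie in distinct orbits and carry no U-turn, and (i) holds.

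Now suppose that $f\colon S\to T$ is as above. Two edges with the same image under $f$ lie in distinct orbits, because $G$ acts freely on the edges of $T$. So $f$ factors as a finite sequence of equivariant folds. Replacing $S$ by the penultimate tree, we may assume that $f$ is a single fold, identifying $[u,u_1]$ with $[u,u_2]$.

The vertices of $S$ with nontrivial stabilizer map bijectively onto $\calv$. Therefore one of $u_1,u_2$, say $u_1$, has trivial stabilizer. The fold identifies only vertices in the orbits of $u_1$ and $u_2$, so $u_2$ has nontrivial stabilizer.

Let $e'$ be the image of the direction $[u_1,u]$, and let $E$ be the set of images of the other directions at $u_1$. The set $E$ is nonempty because lines cover $S$. Every preimage of a direction $e\in E$ is based at $u_1$. This has two consequences. First, each turn of $\calp$ containing $e$ lifts to $u_1$, so it is contained in $E\cup\{e'\}$. Second, if $a\neq1$ fixes $f(u_1)$, then every preimage of $ae$ is based at $au_1\neq u_1$, so $ae\notin E\cup\{e'\}$.

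Hence the directions in $E$ lie in distinct orbits and carry no U-turn. If $|E|\geq2$ we have (i), and if $|E|=1$ we have (ii).
\end{proof}

\subsection{An automorphism with one exceptional direction}

Write $G=A_1\ast B_1\ast\dots\ast B_n$, where each $B_i$ is either one of $A_2,\dots,A_k$ or the cyclic group on a basis element $x_i$ of $\F_m$. Subscripts are taken modulo $n$. Let $o\in\calv$ be the vertex $A_1$. Let $w_i\in\calv$ be $B_i$ in the first case and $x_io$ in the second.

From now on, $T$ is the peripheral tree whose edges are the translates of the edges $e_i=[o,w_i]$. We also write $e_i$ for the corresponding direction at $o$, and $\bar e_i$ for the reverse direction.

Let $G_i$ be generated by $A_1$ and the $B_l$ with $l\neq i$. Let $U_i\subset T$ be the subtree formed by the $G_i$-translates of the edges $e_l$ with $l\neq i$. As the vertex groups are nontrivial and finitely generated, there is a finite set $\calt_i$ of turns in $U_i$ with two properties:
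\begin{itemize}
\item it contains a U-turn at each orbit of directions of $U_i$;
\item any two edges of $U_i$ are joined by a chain of $G_i$-translates of turns in $\calt_i$.
\end{itemize}

A U-turn is available at every vertex, so a reduced path in $U_i$ can be continued to cross a translate of any chosen direction of $U_i$. We can therefore choose $g_i\in G_i$ so that the geodesic $p_i=[o,g_io]$ begins with $e_{i+1}$ and takes a translate of every turn in $\calt_i$. Let $s_i$ be the direction at $o$ such that $g_is_i$ points back along $p_i$. Multiplying $g_i$ on the right by an element of $A_1$ if necessary, we arrange that
\begin{equation}\label{eq:legal}
s_i\neq e_{i-1}.
\end{equation}

Let $\tau_i$ be the automorphism that is the identity on $G_i$, and that conjugates $B_i$ by $g_i$ in the first case and sends $x_i$ to $g_ix_i$ in the second. Define
\[\phi=\tau_1\tau_2\cdots\tau_n.\]
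Its outer class lies in $\out(G;\calf^t)$.

We let these automorphisms act on $T$ by permuting $\calv$ and sending edges to geodesics. Thus $\tau_i$ fixes $U_i$ and sends $e_i$ to $p_i\cup g_ie_i$. The only turns that it folds are the translates of $\{e_i,e_{i+1}\}$.

A reduced path or line is \emph{$i$-good} if, whenever it contains an edge $\gamma e_i$ with $\gamma\in G$, it also contains $\gamma s_i$. We say \emph{good} for $1$-good. A \emph{block of level $j$} is the geodesic joining the endpoints of $\phi^j(e)$, for an edge $e$ of $T$. There are $n$ orbits of blocks of each level.

\begin{lemma}\label{le:blocks}
\begin{enumerate}
\item The map $\phi$ takes edges, good paths and good lines to good paths and lines, with no cancellation.
\item Each block of level $j+1$ is a concatenation of blocks of level $j$, including one from every orbit. Blocks of level $j$ have length at least $2^j$.
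\item Each block of level $2$ takes a translate of the turn $\{e_1,s_1\}$, and a U-turn at every orbit of directions other than that of $e_1$.
\item If $\sigma$ is a block of level $2$, then the finite set of $\gamma\in G$ for which $\sigma\cap\gamma\sigma$ contains an edge generates $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:legal}, an $(i+1)$-good path takes no translate of $\{e_i,e_{i+1}\}$. A single edge takes no turn at all. In both cases the image under $\tau_i$ is reduced. This image contains translates of $e_i$ only inside translates of $p_i\cup g_ie_i$, so it is $i$-good. Applying $\tau_n,\dots,\tau_1$ in turn proves (1).

We have $\phi(e_i)=\tau_1\cdots\tau_{i-1}(p_i\cup g_ie_i)$. The path $p_i\cup g_ie_i$ crosses every orbit of edges, and applying $\tau_l$ without cancellation preserves this property. Part (2) follows, as $n\geq2$.

By (2), a block $\sigma$ of level $2$ contains translates of
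\[\phi(e_1)=p_1\cup g_1e_1\qquad\text{and}\qquad\phi(e_2)=\tau_1(p_2\cup g_2e_2).\]
The first path takes the turn $g_1\{e_1,s_1\}$ and a U-turn at each orbit of directions of $U_1$. The path $p_2$ takes a U-turn at a translate of $\bar e_1$, and $\tau_1$ sends this to another such U-turn. This proves (3).

The set in (4) is finite because $G$ acts freely on edges. Let $R$ be the subgroup that it generates. Color each edge of $\gamma\sigma$ with the coset $\gamma R$. This is a well-defined equivariant coloring of the edges of $T$.

Since $\sigma$ takes a translate of each turn in $\calt_1$, all edges of $U_1$ have the color of $e_2$. So $G_1$ fixes this color. In the same way, the translate of $\tau_1(p_2)$ in $\sigma$ shows that all edges of $\tau_1(U_2)$ have one color, which is fixed by $\tau_1(G_2)$. This is again the color of $e_2$, because $\tau_1(U_2)$ contains the path $\tau_1(e_1)$, which begins with $e_2$. The groups $G_1=\tau_1(G_1)$ and $\tau_1(G_2)$ generate $G$. So $G$ fixes a coset of $R$, and $R=G$.
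\end{proof}

We call a path or line in $T$ \emph{marked} if it contains a block of level $2$. One marked axis controls a whole sparse family:

\begin{proposition}\label{pr:forced}
If some element of a sparse family has a marked axis in $T$, then every element of the family has a good axis in $T$.
\end{proposition}

\begin{proof}
Lemma~\ref{le:blocks}(3) rules out alternatives (i) and (iii) of Lemma~\ref{le:whitehead}. In alternative (ii), it shows that $e$ is a translate of $e_1$ and that $e'$ is the corresponding translate of $s_1$.
\end{proof}

\subsection{A height function}

Let $T_j=\phi^jT$ for $j\in\Z$. We transport the words \emph{good}, \emph{marked} and \emph{block} to $T_j$ using $\phi^j$. A block of level $l$ in $T_j$ is then the $T_j$-geodesic of an edge of $T_{j+l}$. For an element $\gamma$ of a sparse family, define
\[h(\gamma)=\sup\{\,j\mid\text{the axis of $\gamma$ in $T_j$ is marked}\,\}.\]

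Sparse families are permuted by $\phi$, so Proposition~\ref{pr:forced} holds in each $T_j$. Suppose that the axis of $\gamma$ in $T_j$ is marked, and that $\gamma'$ lies in a sparse family with $\gamma$. Then the axis of $\gamma'$ in $T_j$ is good. By Lemma~\ref{le:blocks}, its axis in $T_{j-l}$ is good and is a concatenation of blocks of level $l$, for every $l\geq0$.

Taking $\gamma'=\gamma$ and $l=j\geq0$ shows that $\gamma$ has translation length at least $2^j$ in $T$. Thus $h(\gamma)<\infty$. We also obtain two facts:
\begin{itemize}
\item[(H1)] If $\gamma$ and $\gamma'$ lie in a common sparse family, then $h(\gamma')\geq h(\gamma)-2$.
\item[(H2)] If $l\geq0$ and $i+l\leq h(\gamma)$, then the axis of $\gamma$ in $T_i$ is a concatenation of blocks of level $l$.
\end{itemize}

Because $k+m\geq3$, every vertex $\xi$ of $\FS$ has non-peripheral elliptic elements. They all lie in one sparse family of kind (a); for an HNN extension with vertex group $B$, take $B'$ to be generated by the stable letter. Let $h(\xi)$ be the largest height of such an element.

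\begin{proposition}\label{pr:height}
The function $h$ is finite and Lipschitz on the vertices of $\FS$, and $h(\phi\xi)=h(\xi)+1$. In particular, $\phi$ is loxodromic. If $\xi$ is a collapse of a peripheral tree $S$, then $|h(\gamma)-h(\xi)|\leq4$ for each edge loop $\gamma$ of $S$.
\end{proposition}

\begin{proof}
Let $\xi$ and $\xi'$ be adjacent, and take a common refinement $S$ with two orbits of edges. If $S$ has a non-peripheral elliptic element, then $h(\xi')\geq h(\xi)-2$ by (H1).

Otherwise all vertex groups of $S$ are trivial or peripheral. The number of orbits of edges is then $n$ plus the number of orbits of vertices with trivial stabilizer. As $n\geq2$, the tree $S$ is peripheral. Some edge loop of $S$ is elliptic in $\xi$, and some edge loop is elliptic in $\xi'$. So $h(\xi')\geq h(\xi)-4$ by (H1).

Edge loops of $T$ have marked axes in $T_{-2}$. Hence $h$ is finite at the one-edge collapses of $T$. By connectivity it is finite and Lipschitz everywhere. Equivariance is immediate from the definition, and it forces $d(\xi,\phi^j\xi)$ to grow linearly. The last statement follows from (H1), since some edge loop of $S$ is elliptic in $\xi$.
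\end{proof}

\subsection{Proof of Theorem~\ref{th:free}}

\begin{proposition}\label{pr:wpd}
The element $\phi$ is WPD for the action of $\out(G;\calf)$ on $\FS$.
\end{proposition}

\begin{proof}
Let $\xi$ be a one-edge collapse of $T$, put $\xi_j=\phi^j\xi$, and fix $D$. Suppose that $g$ moves both $\xi_{-N}$ and $\xi_N$ by at most $D$. We will show that there are finitely many such $g$ once $N$ is large. All constants below are independent of $g$ and $N$.

The sequence $(\xi_j)$ is a quasigeodesic in a hyperbolic graph. So $g$ and $g^{-1}$ move each $\xi_j$ with $|j|\leq N$ by a bounded amount. By Proposition~\ref{pr:height}, there is an integer $E\geq0$ such that
\begin{equation}\label{eq:close}
|h(\gamma)-j|\leq E\quad\text{for every edge loop $\gamma$ of $g^{\pm1}T_j$, whenever $|j|\leq N$.}
\end{equation}

\textbf{Step 1. If $N\geq2E+3$, then $d_T$ and $d_{gT}$ are $K$-bi-Lipschitz for a constant $K$.}

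Let $i=-E-2$ and $S=gT_{-2E-3}$. Let $b$ be the largest length of a block of level $2$.

By \eqref{eq:close} and (H2), the axis in $T_i$ of an edge loop of $gT$ is a concatenation of blocks of level $2$. So if $\lambda$ is the $T_i$-geodesic of an edge of $gT$, every subpath of $\lambda$ of length $2b$ is marked. On the other hand, edge loops of $S$ have height less than $i$. Hence the $T_i$-geodesic of an edge of $S$ is not marked, and it meets $\lambda$ in a path of length less than $2b$.

An edge of $gT$ has $S$-length at most $q$, where $q$ is the largest length of a block of level $2E+3$. Thus $\lambda$ is covered by the $T_i$-geodesics of $q$ edges of $S$, and has length at most $2bq$.

This bounds $d_{T_i}$, and therefore $d_T$, by a constant multiple of $d_{gT}$. The same argument for $g^{-1}$ gives the opposite inequality.

By stability of quasigeodesics in trees, there is now a constant $r$ with the following property. For each non-peripheral element, the vertex sets of its axes in $T$ and in $gT$ are at Hausdorff distance at most $r$ in the metric $d_T$.

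\textbf{Step 2. A block with long self-overlaps.}

Choose $P$ with $2^P\geq K(2r+1)$, and let $\sigma$ be a block of level $P+2$. Apply $\phi^P$ to the conclusion of Lemma~\ref{le:blocks}(4). We obtain a finite generating set $\Sigma$ of $G$ such that, for each $\gamma\in\Sigma$, the path $\sigma\cap\gamma\sigma$ contains a block of level $P$.

Let $Q$ be twice the largest length of a block of level $P+3$. In a concatenation of such blocks, each subpath of length $Q$ contains a translate of $\sigma$. Choose $M$ with $2^M>2(KQ+2r+1)$, and fix
\[N\geq\max\{2E+3,\ P+3,\ M+E\}.\]

\textbf{Step 3. Matching blocks.}

Let $\delta$ be an edge loop of $gT_N$. By \eqref{eq:close} and (H2), its axis in $T$ is a concatenation of blocks of level $M$. Let $\lambda$ be one of them.

Choose an automorphism $\alpha$ representing $g$. It gives an isomorphism of trees $T\to gT$. The axis of $\delta$ in $gT$ is the image under $\alpha$ of a concatenation of blocks of level $N$, and hence of blocks of level $P+3$.

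Take a subpath of this axis of length $Q$, starting within $d_T$-distance $r$ of a middle vertex of $\lambda$. It has $d_T$-diameter at most $KQ$ and lies within $r$ of the axis in $T$. By the choice of $M$, all its vertices are within $r$ of $\lambda$. It also contains a translate of $\alpha(\sigma)$.

After composing $\alpha$ with an inner automorphism, we may therefore assume that every vertex of $\alpha(\sigma)$ is within $d_T$-distance $r$ of $\lambda$, and that $\lambda$ is one of $n$ fixed representatives for the blocks of level $M$.

Now let $\gamma\in\Sigma$. Choose vertices $u,u'\in\sigma\cap\gamma\sigma$ with $d_T(u,u')\geq2^P$. Then $\alpha(u)$ and $\alpha(u')$ are both within $r$ of $\lambda$, and both within $r$ of $\alpha(\gamma)\lambda$. By Step~1,
\[d_T(\alpha(u),\alpha(u'))\geq 2^P/K\geq2r+1.\]
It follows that $\lambda$ and $\alpha(\gamma)\lambda$ share an edge. Since $G$ acts freely on edges, this leaves finitely many possibilities for $\alpha(\gamma)$. As $\Sigma$ is a finite generating set, there are finitely many possibilities for $g$.
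\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:free}]
The group $H$ contains the outer class of $\phi$, which is loxodromic and WPD by Propositions~\ref{pr:height} and \ref{pr:wpd}. It remains to check that $H$ is not virtually cyclic.

Define $\tau$ in the same way as $\tau_1$, but using a non-peripheral element $g\in G_1$ in place of $g_1$. Its class lies in $H$, and it fixes the vertex of $\FS$ obtained from $T$ by collapsing the translates of $U_1$. It has infinite order, because the edges $[o,g^jw_1]$ of the trees $\tau^jT$ have unbounded length in $T$. A virtually cyclic group cannot contain both a loxodromic element and an elliptic element of infinite order.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{s:sufficient}

We now show that each of the three conditions is sufficient.

The active subgraph $Y$ is invariant by its definition, and it is preserved by graph symmetries. So $R_Y$ is defined on all of $\out(A_\G)$. The next lemma controls the kernels that arise.

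\begin{lemma}\label{le:finite}
Suppose that $\Delta$ contains $Y$, and meets every component of $\G-\st(y)$ whenever this graph has more than one component. Then only finitely many elements of $\out(A_\G)$ act trivially on $\Delta$.
\end{lemma}

\begin{proof}
It is enough to show that $O_\Delta$ is finite. The generators in Theorem~\ref{th:DW} include no transvections, because $Y\subset\Delta$. The extended partial conjugations among them are inner. So $O_\Delta$ is generated by inversions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
The forward implication was proved in Section~\ref{s:necessary}. For the converse, by Lemma~\ref{le:ah}(c) it suffices to find a homomorphism with finite kernel and acylindrically hyperbolic image.

\textbf{Condition (1).}
The map $R_Y$ has finite kernel by Lemma~\ref{le:finite}. Its image is $\out(A_Y)\cong\gl(2,\Z)$, which has a non-abelian free subgroup of finite index.

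\textbf{Condition (2).}
Each of Laurence's generators has, up to an inner automorphism, a representative preserving both $A_Y$ and $A_C$. For a graph symmetry this follows from the uniqueness of $C$. For $\pi_J^y$ with $y\in Y$, we arrange that $J$ misses $C$. Partial conjugations by other vertices are inner, and transvections involve only vertices of $Y$.

No edge joins $Y$ to $C$. So an element normalizing both $A_Y$ and $A_C$ lies in $A_{\lk(Y)\cap\lk(C)}$, and centralizes both. Restriction therefore gives a well-defined homomorphism
\[(\theta,\theta')\colon\out(A_\G)\to\aut(A_Y)\times\aut(A_C).\]
Its kernel acts trivially on $Y\cup C$, so it is finite by Lemma~\ref{le:finite}. The image of $\theta'$ is generated by inversions and graph symmetries, so it is finite. Hence $\ker\theta$ is finite.

For $y\in Y$, conjugate all components of $\G-\st(y)$ except $C$ by $y$. This automorphism maps under $\theta$ to conjugation by $y$. The image of $\theta$ thus contains the inner automorphisms of $A_Y$, which form an infinite normal subgroup of $\aut(A_Y)$. Since $Y$ has at least two vertices and is not a join, $\aut(A_Y)$ is acylindrically hyperbolic by Genevois' theorem \cite{Gen}. So is the image of $\theta$, by Lemma~\ref{le:ah}(a).

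\textbf{Condition (3).}
The map $R_Y$ has finite kernel by Lemma~\ref{le:finite}. Let $L=\lk(Y)$. Every component of $\G-L$ meets $Y$, since otherwise it would be passive. Let $D_1,\dots,D_k$ be the components with at least two vertices, and let $x_1,\dots,x_m$ be the remaining components. Then $k+m\geq3$ and
\[A_Y=A_{Y\cap D_1}\ast\dots\ast A_{Y\cap D_k}\ast\langle x_1,\dots,x_m\rangle.\]
Let $\calf$ consist of the groups $A_{Y\cap D_i}$.

The subgraph $D_i\cup L$ is invariant, by the second paragraph of the proof of Lemma~\ref{le:invariant}. Hence its intersection $Y\cap D_i$ with $Y$ is invariant. Graph symmetries permute these subgraphs, so the image of $R_Y$ lies in $\out(A_Y;\calf)$.

By Fouxe-Rabinovitch's theorem \cite{FR}, the group $\out(A_Y;\calf^t)$ is generated by the inversions of the $x_j$, the transvections $x_j\mapsto x_jy$ with $y\in Y-\{x_j\}$, and the conjugations of one factor $A_{Y\cap D_i}$ by a vertex $y\in Y-D_i$. Each of these extends to $A_\G$, because $\lk(x_j)=L\subset\lk(y)$ and $D_i$ is a component of $\G-\st(y)$. So the image of $R_Y$ contains $\out(A_Y;\calf^t)$, and Theorem~\ref{th:free} applies.
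\end{proof}

\section{Examples}\label{s:examples}

\begin{example}[Graphs in which every vertex is active]
If $Y=\G$, there are no passive components and $\lk(Y)=\varnothing$. Theorem~\ref{th:main} says that $\out(A_\G)$ is acylindrically hyperbolic exactly when $\G$ has two vertices or has at least three components.

This applies to every disconnected graph. An isolated vertex is dominated by all other vertices. Any other vertex either dominates the rest of its component, or has a star with disconnected complement.

It also applies to every tree with an edge. A leaf and its neighbor are comparable, and the star of any other vertex separates. So a single edge is the only tree for which $\out(A_\G)$ is acylindrically hyperbolic.
\end{example}

\begin{example}[Adding a basepoint]
Let $\Delta$ be a nonempty graph with $Z(\Delta)=\varnothing$. Take a cycle with vertices $c_1,\dots,c_7$, and form $\G$ by joining every vertex of $\Delta$ to $c_1,c_2,c_3$ and $c_4$.

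No $c_i$ is active. For each $y\in\Delta$, the graph $\G-\st(y)$ is the disjoint union of the nonempty graph $\Delta-\st(y)$ and the path $C=\{c_5,c_6,c_7\}$. Thus $Y=\Delta$, and $C$ is the unique passive component. So $\out(A_\G)$ is acylindrically hyperbolic if and only if $\Delta$ is not a join.

The homomorphism $\theta$ of Section~\ref{s:sufficient} has finite kernel, and here it maps onto $\aut(A_\Delta)$. Therefore every group covered by Genevois' theorem occurs under condition (2), up to finite kernel.
\end{example}

\end{document}
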